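\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{theorem2}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{An effective Giroux Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the contactomorphism problem is decidable for closed tight contact $3$--manifolds whose Giroux torsion is at most a given constant. No hypothesis is placed on the underlying manifold. It follows that the number of positive stabilisations needed in the Giroux Correspondence for these manifolds has a computable bound, and that there is an algorithm to decide whether two Legendrian surgery diagrams describe the same contact manifold. The proof follows a Heegaard splitting with a Legendrian spine through a sequence of stabilisations and bypasses. Although the twisting of the spine is not bounded, we confine the uncontrolled part of the contact structure to Seifert fibred pieces, which are then treated directly.
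\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is how to decide whether two tight contact $3$--manifolds are the same. For smooth $3$--manifolds, the corresponding problem has an algorithmic solution as a consequence of geometrisation \cite{Ku,Ma}. We prove a contact counterpart, using convex surfaces and normal surface theory.

Giroux showed that two abstract open books support contactomorphic contact manifolds exactly when they have a common positive stabilisation \cite{Gi02}. Complete proofs were given by Licata--V\'ertesi in the tight case \cite{LV}, and by Breen--Honda--Huang and Licata--Scharitzer--V\'ertesi in general \cite{BHH,LSV}. Thus a search through all stabilisations will confirm that two open books are equivalent whenever they are. The proofs give no indication of when to abandon the search, since the number of stabilisations they produce depends on an isotopy that is not known in advance.

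Algorithms are available in two relative settings. Honda classified the tight contact structures on a handlebody with fixed convex boundary by a finite procedure \cite{Ho4}, and Dynnikov--Prasolov showed how to compare Legendrian links in the standard $3$--sphere \cite{DP}. For closed manifolds, the closest result is the finiteness theorem of Colin--Giroux--Honda. Recall that the \emph{Giroux torsion} of $(M,\xi)$ is the supremum of the integers $k$ for which
\[\big(T^2\times[0,2\pi k],\ \ker(\cos\theta\,dx-\sin\theta\,dy)\big)\]
embeds in $(M,\xi)$. They prove that a closed $3$--manifold carries only finitely many tight contact structures of given torsion, up to contactomorphism, and they ask for effective versions of their results \cite{CGH}. Their argument produces a list with repetitions. Our main theorem detects the repetitions.

\begin{theorem2}\label{thm:alg}
For each $t\ge0$ there is an algorithm which takes two abstract open books, one of which supports a tight contact structure with Giroux torsion at most $t$, and decides whether the supported contact manifolds are contactomorphic.
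\end{theorem2}

The manifold is part of the input, and it may be toroidal, Seifert fibred or reducible. Say that an open book has \emph{size} at most $n$ if its page has first Betti number at most $n$ and its monodromy is a word of length at most $n$ in a standard set of Dehn twists.

\begin{theorem2}[Effective Giroux Correspondence]\label{thm:GC}
For each $t\ge0$ there is a computable function $f_t$ with the following property. If two open books of size at most $n$ support contactomorphic tight contact manifolds with Giroux torsion at most $t$, then they become isomorphic after at most $f_t(n)$ positive stabilisations of each.
\end{theorem2}

The case $t=0$ covers every strongly fillable contact structure \cite{Gay} and every contact structure with non-zero Ozsv\'ath--Szab\'o invariant \cite{GHV}. For Legendrian surgeries the hypothesis is therefore automatic:

\begin{corollary}\label{cor:stein}
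There is an algorithm which decides whether Legendrian surgeries on two given links in standard $\#^k S^1\times S^2$ and $\#^l S^1\times S^2$ are contactomorphic. In particular, the Stein fillable contact $3$--manifolds can be algorithmically listed without repetition.
\end{corollary}

We begin with a Heegaard splitting in which one handlebody is a standard neighbourhood of a Legendrian graph. Any two smoothly isotopic Legendrian graphs of this kind are related by stabilisations, and we try to lower the most stabilised graph in such a sequence. As in \cite{CGH}, a graph with few destabilisations is of bounded complexity outside a domain fibred by Legendrian intervals. We record a bounded piece of the contact manifold outside this domain, called an \emph{anchor}, whose complement is assembled from Seifert manifolds.

The difficulty is to show that the anchors found at different moments are related in a bounded way. An anchor can be carried through a long sequence of destabilisations, but it becomes more complicated each time it obstructs one. The key step is to \emph{reset} it: we temporarily give back a bounded number of destabilisations, and in exchange obtain an anchor whose complexity is independent of its history. This reduces the problem to Seifert manifolds, where it can be solved by cutting along vertical annuli.

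\subsection{Reading guide and open questions}
Section~\ref{sec:background} collects the results we quote and explains what we mean by a bounded description of a contact manifold; experts need only read Section~\ref{sec:models}. Section~\ref{sec:seifert} treats Seifert manifolds. Section~\ref{sec:decomp} introduces skeleta and anchors. The fibred domains used there are due to Colin--Giroux--Honda, and our use of disjoint convex surfaces follows Honda's state traversal \cite{Ho4}. The reset is carried out in Section~\ref{sec:reset}, the main theorems are proved in Section~\ref{sec:proof}, and the final section explains where the torsion bound is used.

The following questions are not answered here.

\begin{question}
Does Theorem~\ref{thm:alg} hold without a bound on the Giroux torsion?
\end{question}

\begin{question}
Is isotopy of tight contact structures decidable on toroidal manifolds?
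\end{question}

\begin{question}
Our bounds come from searches that are known to terminate. How fast must $f_0$ grow?
\end{question}

\section{Background}\label{sec:background}

Manifolds are compact and oriented, and contact structures are positive and co-oriented. Boundaries are convex, and contact manifolds with boundary are considered up to weak contactomorphism, as in \cite[Section 2]{LV}. We assume familiarity with convex surface theory \cite{Gi91,Ho1}.

\subsection{Convex surfaces and bypasses}\label{sec:convex}

We use Giroux flexibility and Legendrian realisation without comment, including the fact that the Legendrian realisation of an arc on a convex surface is unique up to Legendrian isotopy. We also need the following.

\begin{enumerate}
\item[(F1)] Two tight contact structures on $B^3$, or on $S^2\times I$, which agree near the boundary are isotopic relative to the boundary \cite{El}.
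\item[(F2)] Convex surfaces which are smoothly isotopic relative to their Legendrian boundary are related by convex isotopies and bypass attachments \cite{Co,Ho4}. In particular, they are joined by a sequence of convex surfaces in which consecutive terms have disjoint interiors.
\item[(F3)] Smoothly isotopic Legendrian tangles become Legendrian isotopic after stabilisation. The same holds for Legendrian graphs with the same cyclic orders at the vertices \cite{FT,LSV}.
\item[(F4)] Let $c$ be a bypass attaching arc on the boundary of a tight ball. It meets the dividing curve $\Gamma$ at its centre, at an end reached through the positive region, and at an end reached through the negative region. For one cyclic order of these three points on $\Gamma$, the attachment is trivial and a bypass along $c$ exists in the ball. For the other order there is no such bypass \cite{Ho4}.
\end{enumerate}

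\begin{lemma}\label{lem:arcs}
Let $a$ and $a'$ be unknotted Legendrian arcs in a tight ball which agree near their endpoints. Then $a$ and $a'$ are joined by stabilisations and destabilisations along which the twisting stays between $\min(tw(a),tw(a'))-1$ and $\max(tw(a),tw(a'))$. If both are obtained by destabilising the same arc once, then they are Legendrian isotopic or have a common destabilisation.
\end{lemma}

\begin{proof}
Close the arcs up to unknots in the standard $3$--sphere. By \cite{EF}, both are iterated stabilisations of a single arc. The claims follow because positive and negative stabilisations commute.
\end{proof}

\subsection{Convex tori}

Let $C$ be a tight solid torus or a tight rotative thickened torus, with one boundary component designated as \emph{outer}. A \emph{level} is a convex torus in $C$ parallel to the boundary, and it is \emph{simple} if it has two dividing curves. Two levels are \emph{equivalent} if a contactomorphism fixing $\partial C$ carries one to the other. The slopes of the levels, lifted to the universal cover of the circle of slopes, fill an interval $I(C)$. This interval starts at the outer slope and ends at the other boundary slope or, for a solid torus, at the meridian, which is excluded.

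\begin{lemma}\label{lem:levels}
\leavevmode
\begin{enumerate}
\item Given a level $T$ and $r\in I(C)$, there is a simple level at $r$ disjoint from $T$.
\item Two simple levels at an interior point $r\in I(C)$ are equivalent if the layers separating them from the outer torus have the same relative Euler class. This always holds if $C$ is a thickened torus that is not minimally twisting. It also holds if $r$ is a vertex of the shortest Farey path across $I(C)$ which either separates two continued fraction blocks or is adjacent to the meridian.
\item Any two simple levels at the initial point of $I(C)$ are joined, up to equivalence, by a sequence of levels of that slope with at most four dividing curves, consecutive terms being disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements are part of the classification of tight contact structures on $C$ \cite{Gi00,Ho1}; see \cite{Ho3} for boundaries with more than two dividing curves.

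For the third, induct on the number $2k$ of outer dividing curves. If $k\le2$, use the outer torus itself. Otherwise, the layer cut off by each level begins with a bypass joining two adjacent dividing curves. Removing a bypass that joins curves $i,i+1$ has the same result as attaching from outside a layer that joins curves $i+1,i+2$, or curves $i-1,i$ \cite{Ho3}. So the result depends only on $i$, and, as it is tight, $C$ has no bypass joining $i+1,i+2$. The two first bypasses thus involve equal or disjoint pairs of curves. In the second case, the same description shows that each survives the removal of the other, with the same result in either order. Now apply the inductive hypothesis.
\end{proof}

\subsection{Models and windows}\label{sec:models}

Fix $t$ for the rest of the paper. A contact manifold is \emph{mild} if it is tight and has Giroux torsion at most $t$. Submanifolds of a mild manifold are mild.

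A \emph{model} is a finite contact handle decomposition whose attaching data are drawn on triangulated surfaces. Its \emph{size} is the length of this description. Boundaries are parametrised, and contactomorphisms are required to respect the parametrisation. If two tight models are contactomorphic, this can be verified by a finite computation, called a \emph{certificate}: one exhibits a PL homeomorphism, followed by the stabilisations of a Legendrian $1$--skeleton and the bypasses on its spanning discs supplied by (F1)--(F3). The presence of an overtwisted disc or of a torsion layer can be verified similarly.

A quantity is \emph{bounded} if an upper bound can be computed from the data under discussion. We will repeatedly obtain bounds by searching. Suppose that we have a computable finite list of configurations, and that each mild configuration admits some finite, checkable object. Examples are a certificate, a PL isotopy, or a Legendrian isotopy encoded by fronts in Darboux charts. Searching in parallel for the object and for a failure of mildness then terminates, and this bounds the size of the object.

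\begin{definition}
A class of triangulated $3$--manifolds is \emph{effective} if, given a member $X$ and an integer $n$, one can compute $n'$ such that:
\begin{enumerate}
\item every mild contact structure on $X$ whose dividing set has length at most $n$ has a model of size at most $n'$;
\item any two contactomorphic mild models of $X$ of size at most $n$ have a certificate of size at most $n'$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:base}
The following are effective: balls, solid tori, thickened tori, lens spaces (including $S^3$ and $S^1\times S^2$), and closed flat manifolds. So are circle bundles with non-empty boundary, provided that all boundary dividing curves are required to be fibres.
\end{proposition}

\begin{proof}
It is enough to have a computable finite list which contains each mild structure exactly once, up to contactomorphism. For the first four classes this is provided by \cite{El,Gi00,Ho1,Ho3}. There are six flat manifolds, and for our fixed $t$ they carry finitely many mild structures \cite{CGH}, so a finite table suffices.

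The tight structures on a circle bundle as in the statement are invariant along the fibres, and are classified by a multicurve in the base with no contractible component \cite{Gi01,Ho2}. (For a non-orientable base, the multicurve is found by the same cutting along vertical annuli, and it is unique because its lift to the orientation cover is.) The boundary determines the number of arcs, and mildness bounds the number of mutually parallel closed curves. Up to diffeomorphisms of the base fixing the boundary, such multicurves form a computable finite list.
\end{proof}

\begin{definition}
Fix an effective class. A \emph{window} in $(X,\xi)$ is a contact embedding of a model $Q$ such that the components of its complement belong to this class. A nested pair of windows $Q\subset Q'$ has \emph{size} at most $H$ if the following all have size at most $H$: the two models, a model for $Q'\setminus Q$, a certificate identifying its union with $Q$ as $Q'$, and a triangulation of $X$ compatible with these. Two windows are \emph{$H$--linked} if they are joined by a sequence of windows in which consecutive terms either form a nested pair of size at most $H$ or differ by a contactomorphism of $X$.
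\end{definition}

We write \emph{linked} when $H$ is bounded. The length of the sequence is unrestricted. A model of $X$ is itself a window, and standard neighbourhoods of Legendrian graphs and convex surfaces are always given their evident models.

\begin{lemma}\label{lem:glue}
A mild contact manifold with a window of bounded size has a model of bounded size. Two linked models of a mild contact manifold have a certificate of bounded size.
\end{lemma}

\begin{proof}
A window of bounded size is completed to a model of bounded size by modelling its complement. Do this for the larger member of each nested pair in the sequence. Consecutive completions share a window $Q$, and they restrict to contactomorphic models of $X\setminus Q$ of bounded size, so they have a certificate of bounded size. There are boundedly many models of bounded size, so after deleting repetitions the sequence has bounded length.
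\end{proof}

\section{Seifert manifolds}\label{sec:seifert}

We show in three steps that Seifert manifolds are effective. At each step, windows are taken with respect to the classes already known to be effective.

A \emph{fibre} will mean a Legendrian knot that is smoothly isotopic to a regular fibre and has twisting $-q\le0$ relative to the fibration. Two fibres are \emph{parallel} if their union is isotopic to a pair of regular fibres. A convex torus is \emph{vertical} if its dividing curves are isotopic to regular fibres.

Let $X$ be a Seifert manifold with a distinguished boundary torus $\partial_0X$. Fix sufficiently many disjoint fibres on $\partial_0X$; these are ruling curves, or Legendrian divides on a folded copy of $\partial_0X$ if it is vertical. A \emph{dissection} is a system of disjoint convex annuli with boundary on these fibres which is isotopic to a union of Seifert fibres and cuts $X$ into \emph{cells}. Each cell must be a solid torus containing at most one singular fibre, or a collar of another boundary component. The outer torus of a cell is the one facing the annuli.

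Arc systems in the base are connected by flips, so by (F2), any two dissections are related by adding and deleting annuli. By a fibre \emph{in a cell} we mean one lying on a level. Fibres in different cells, or on disjoint levels, are parallel. A fibre in a cell remains a fibre in a cell when an annulus is deleted.

In the next two proofs we assign to each dissection a window of bounded size, and show that all of these windows are linked. Any model of $X$ contains a dissection, found by searching, whose window is linked to the model. Lemma~\ref{lem:glue} then shows that $X$ is effective.

\begin{proposition}\label{prop:vertical}
Seifert manifolds with a vertical boundary component are effective.
\end{proposition}

\begin{proof}
Take this component to be $\partial_0X$. The outer torus of each cell contains a fibre of twisting zero, so it is vertical. In each cell that contains a singular fibre or a non-vertical component of $\partial X$, choose a simple vertical level. A neighbourhood of these levels is a window, since its complement consists of solid tori, thickened tori and a circle bundle with vertical boundary.

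By Lemma~\ref{lem:levels}(1) and (3), any two choices in a cell are joined, up to equivalence, by a sequence of consecutively disjoint vertical levels with at most four dividing curves. The resulting windows are therefore linked. A choice of levels for a dissection is also a choice for any dissection obtained by deleting an annulus.
\end{proof}

\begin{proposition}\label{prop:boundary}
Seifert manifolds with non-empty boundary are effective.
\end{proposition}

\begin{proof}
We may assume that no boundary component is vertical. Measure slopes so that the fibre has slope $\infty$ and slopes increase on moving into a cell. Call a dissection \emph{steep} if some outer slope is infinite or exceeds a large constant $b$ in absolute value.

Suppose that no outer slope is infinite. Then every annulus has a dividing arc running from one side to the other, so its dividing set is one of boundedly many, up to Dehn twists along its core. Such a twist changes the outer slopes on the two sides of the annulus by $+1$ and $-1$. Hence the sum of the outer slopes is bounded. Moreover, a combination of twists which changes no outer slope is induced by a diffeomorphism of $X$ fixing the boundary. For a dissection that is not steep, a neighbourhood of $\partial_0X$ and the annuli is therefore a window $Q$ of bounded size. If $L$ is a fibre of twisting zero in a cell, then $Q$ and $\nu(L)$ are linked through their union, which is a window by Proposition~\ref{prop:vertical}.

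For a steep dissection, we claim that some cell contains a fibre $L$ of twisting zero, and that the windows $\nu(L)$ for all such fibres are linked. Parallel fibres of twisting zero give linked windows, so this is clear if an outer torus is vertical. Otherwise, since the sum of the slopes is bounded, some cell $C$ has very large positive outer slope. Then $I(C)$ passes through $\infty$ almost at once. If $b$ is large enough, Lemma~\ref{lem:levels}(2) applies at this point: in a shortest Farey path, $\infty$ is preceded by a large integer and followed by a bounded one. The simple levels there are thus all equivalent, and by Lemma~\ref{lem:levels}(1), every fibre in a cell is parallel to a Legendrian divide on one of them. This proves the claim.

Finally, compare a dissection with one obtained by deleting an annulus. If the first is steep, a fibre of twisting zero in one of its cells serves for both. If not, both have windows $Q$ of bounded size, and these are nested.
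\end{proof}

\begin{proposition}\label{prop:closed}
Closed irreducible Seifert manifolds are effective.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:base}, we may assume that the manifold $Y$ is neither flat nor a lens space. The fibre-preserving mapping classes then have finite index, with known coset representatives. After trying each of these, we need only consider contactomorphisms isotopic to fibre-preserving maps.

We assign a class $\mathcal I(K)$ of linked windows to every fibre $K$, so that parallel fibres have the same class. If $K$ has twisting $-q$ with $q\le q_0$, for a constant $q_0$ chosen below, take the class of $\nu(K)$. Since a fibre is parallel to its stabilisations, (F3) will show that $\mathcal I$ is constant, and Lemma~\ref{lem:glue} will finish the proof.

Let $q>q_0$, and suppose that $\mathcal I$ has been defined for \emph{better} fibres, meaning those with twisting greater than $-q$. We claim that for each dissection of $Y\setminus\nu(K)$, some cell contains a better fibre, and that all better fibres in cells have the same class.

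If an annulus has a boundary-parallel dividing arc, then it contains a better fibre, and this is parallel to every fibre in a cell. Otherwise each annulus has $2q$ arcs running across it, and on a neighbourhood of $\nu(K)$ and the annuli we may take $\xi$ to be tangent to the Seifert fibres. Let $\chi_0$ be the Euler characteristic of the base of this neighbourhood, and measure slopes using a section over it. By the Poincar\'e--Hopf theorem, the outer slopes $s_i$ satisfy $\sum s_i=\chi_0/q$. Write $m_i=\beta_i/\alpha_i$ for the meridional slopes, and set
\[D_i=\alpha_iq\,(m_i-s_i).\]
These are integers, and they are non-zero by tightness. If every $D_i$ equals $1$, then
\[q\sum m_i=\chi_0+\sum 1/\alpha_i .\]
The right side is the orbifold Euler characteristic of the base, and $\sum m_i$ is the Euler number of $Y$, up to sign. Since $Y$ is not flat, these do not both vanish, so the equation bounds $q$. Choose $q_0$ beyond this bound, and larger than $10\max\alpha_i$.

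Thus some cell $C$ has $D\ge2$ or $D<0$. The Farey neighbours of $m$ below $m$ are the slopes $m-1/(\alpha k)$, where the denominator $k$ runs through an arithmetic progression with difference $\alpha$. So the interior of $I(C)$ contains such a neighbour $r$ with $k\le q/2+\alpha$. Ruling curves on simple levels at $r$, or at the next neighbour $r'$, are better fibres.

A simple level at $r$ bounds a standard neighbourhood of a Legendrian core of $C$, obtained by a fixed number of stabilisations from a core of maximal twisting. By Lemma~\ref{lem:levels}(2), it is determined up to equivalence by the number of these stabilisations that are positive. If two such numbers differ by one, the corresponding solid tori contain equivalent levels at $r'$. Hence the ruling curves on all simple levels at $r$ have the same class. Every fibre in a cell is parallel to one of them by Lemma~\ref{lem:levels}(1), and the claim follows.

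The common class is unchanged by deleting an annulus, so it depends only on $K$; call it $\mathcal I(K)$. A better fibre parallel to $K$ lies in a cell of some dissection, so it has class $\mathcal I(K)$. If $K'$ is parallel to $K$ and has the same twisting, choose a dissection with $K'$ on one of its annuli. A better fibre in a cell is then parallel to both, so $\mathcal I(K)=\mathcal I(K')$.
\end{proof}

\begin{definition}
A \emph{box} is a compact $3$--manifold which can be cut along spheres and discs into punctured Seifert manifolds and punctured balls.
\end{definition}

By geometrisation, a manifold is a box exactly when the fundamental group of each component is a free product of fundamental groups of Seifert manifolds. The class of boxes is closed under adding $0$-- and $1$--handles, cutting along discs, filling in boundary spheres, and attaching $2$--handles to boundary spheres or tori.

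\begin{corollary}\label{cor:box}
Boxes are effective.
\end{corollary}

\begin{proof}
A tight contact manifold determines its prime contact summands uniquely \cite{Co,DG}, and the proof is unaffected by the presence of boundary. So we may assume that the box is irreducible. Fix Legendrian boundaries for a maximal system of compressing discs. Convex discs with these boundaries have boundedly many dividing arcs, so together with a collar of the boundary they form a window of bounded size. By (F2), all such windows are linked.
\end{proof}

From now on, a window is a model whose complement is a box.

\section{Decompositions of contact manifolds}\label{sec:decomp}

In this section and the next, $(M,\xi)$ is a closed tight contact manifold and $\tau$ is a simplicial triangulation of $M$ with $1$--skeleton $G$. Bounds may depend on $\tau$, but never on $\xi$.

\subsection{Skeleta}

Let $U$ be a neighbourhood of $G$ consisting of a ball around each vertex and a tube $D^2\times[0,1]$ around each edge. It is one half of a Heegaard splitting $M=U\cup V$. The triangles of $\tau$ meet $V$ in discs called \emph{faces}. These cut $V$ into balls called \emph{chambers}, and they cut the boundary of each tube into \emph{bands}.

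Give each vertex ball a tight contact structure whose dividing curve passes through the ends of the tubes, and give the tube around the edge $e$ the structure
\[\ker\big(\cos(2\pi n_es)\,dx-\sin(2\pi n_es)\,dy\big).\]
We require $n_e\ge n_0$, where the \emph{floor} $n_0$ is a constant chosen in Section~\ref{sec:proof}.

\begin{definition}
A \emph{skeleton} $\Lambda$ is a contact embedding of such a handlebody in $(M,\xi)$ which is smoothly isotopic to the inclusion. Its \emph{height} is $h(\Lambda)=\sum n_e$. A \emph{state} is a skeleton together with a choice of convex faces with Legendrian boundary. The dividing arcs on the faces are called \emph{chords}.
\end{definition}

We identify a skeleton with its Legendrian core. A \emph{path} is a sequence of skeleta related by Legendrian isotopy and by stabilisation and destabilisation of edges, and its height is the largest height that occurs. By (F3), any two skeleta are joined by a path. By (F2), any two states with the same skeleton are related by moving one face at a time across a bypass in an adjacent chamber. By (F1), the numbers $n_e$ and the chords determine $\xi$ up to isotopy.

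\subsection{Destabilising skeleta}

Consider a chamber $B$ of a state, and let $\Gamma$ be the dividing curve on $\partial B$. The core of each band in $\partial B$ is a Legendrian copy of an edge, called a \emph{passage}. A \emph{triple} is a subarc of a passage which joins three consecutive points of $\Gamma$ and along which there is a bypass in $B$. We consider triples only on edges with $n_e>n_0$.

Attaching the bypass along a triple $x$ to $U$ gives a destabilisation $\Lambda_x$ of $\Lambda$. To obtain a state for $\Lambda_x$, one need only alter the faces near the part of the tube within one turn of $x$. We call this part the \emph{zone} of $x$.

Two disjoint attaching arcs on $\partial B$ are \emph{interleaved} if their points alternate around $\Gamma$. Removing a bypass along $c$ reconnects the three oriented arcs of $\Gamma\setminus c$. This preserves the cyclic order of any three points that lie in at most two of the arcs. So by (F4), if $x$ is not interleaved with $c$, then a bypass along $x$ can be found disjoint from a given bypass along $c$.

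\begin{lemma}\label{lem:spiral}
Let $a$ be a subarc of a passage, meeting $\Gamma$ successively at $p_0,\dots,p_k$.
\begin{enumerate}
\item If $a$ contains no triple, then these points occur around $\Gamma$ in the order $\dots,p_4,p_2,p_0,p_1,p_3,\dots$. We then call $a$ a \emph{spiral}.
\item If $c$ is an attaching arc disjoint from $a$, then between any two triples on $a$ that are interleaved with $c$ there is a triple that is not.
\end{enumerate}
\end{lemma}

\begin{proof}
Consecutive arcs $p_ip_{i+1}$ lie in opposite hemispheres. By (F4), the absence of triples means that the cyclic order of $(p_{i-1},p_i,p_{i+1})$ alternates with $i$. Suppose that $p_0,\dots,p_i$ are ordered as stated. Since $p_ip_{i+1}$ cannot cross $p_{i-2}p_{i-1}$, the point $p_{i+1}$ lies in one of the two gaps adjacent to $p_i$. Alternation selects the gap between $p_i$ and $p_{i-1}$, which proves (1).

For (2), let $I_2$ be the arc of $\Gamma\setminus c$ between the ends of $c$, and let $I_1,I_3$ be the others. Because $a$ misses $c$, it never passes directly between $I_1$ and $I_3$. Furthermore, each of these arcs can be entered and left through only one hemisphere. An interleaved triple visits all three arcs. Between two such triples there are thus consecutive points $y_0,\dots,y_{m+1}$, with $m\ge2$, such that $y_0,y_{m+1}\in I_2$ and the others all lie in $I_1$ or all lie in $I_3$. They cannot form a spiral, since in a spiral $y_1$ and $y_2$ separate $y_0$ from $y_{m+1}$. So they include a triple, and it meets only two of the arcs.
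\end{proof}

\begin{proposition}\label{prop:flexible}
There is a constant $C_1$, depending only on $\tau$, such that any state with more than $C_1$ triples has a passage $a$ with the following properties.
\begin{enumerate}
\item If $x,x'$ are triples on $a$, then $\Lambda_x$ and $\Lambda_{x'}$ are isotopic or have a common destabilisation.
\item For any triple $y$, there is a triple $x$ on $a$ such that $\Lambda_x$ and $\Lambda_y$ have a common destabilisation.
\item For any bypass on a face, there is a disjoint bypass along a triple on $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a passage with many triples. The edge is Legendrian isotopic to the passage, and the destabilisations in (1) are unknotted arcs in a single chamber, so Lemma~\ref{lem:arcs} applies. Lemma~\ref{lem:spiral}(2) provides many triples on $a$ that are not interleaved with a given attaching arc. This proves (3), and it proves (2) once we discard those whose zones meet the zone of $y$.
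\end{proof}

\subsection{Fibred domains}

The material in this subsection adapts \cite{CGH} to our states. A \emph{fibred domain} $N$ is a union of \emph{bricks} $D^2\times I$ glued along their vertical sides, that is, a neighbourhood of a branched surface. Its boundary consists of a horizontal part $\partial_hN$ and a vertical part $\partial_vN$, which is a union of annuli. A surface transverse to the intervals is \emph{carried}, and it is determined by its \emph{weights}, the numbers of its sheets in the bricks. It is \emph{fully carried} if all weights are positive.

Suppose that $\xi_0$ is tangent to the intervals of $N$. A closed carried surface $F$ then has non-singular characteristic foliation, so it consists of tori and Klein bottles. Let $\xi_F$ be the \emph{Lutz modification} which adds a full turn to the contact planes wherever an interval crosses $F$. It agrees with $\xi_0$ outside an arbitrarily small neighbourhood of $F$, and up to isotopy along the intervals it depends only on the weights \cite{CGH}.

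A \emph{prism} is a cylinder $D^2\times I$ in a chamber $B$, meeting $\partial B$ in $\partial D^2\times I$. We require that this annulus meets the passages in vertical arcs and meets $\Gamma$ in two helices which cross those arcs in cyclic order, without forming triples.

\begin{proposition}\label{prop:chart}
Given $C$, one can compute a finite list of pairs $(N,\xi_0)$, where $G$ and the faces meet $N$ in unions of intervals, with the following property. Take a state with at most $C$ triples, and mark at most $C$ chords and turns of edges. Then the state is isotopic to one given by $\xi_F$, for a pair on the list and a surface $F$ fully carried by $N$, with the marked objects outside $N$.

The complement of $N$ is obtained by attaching $2$-- and $3$--handles to a neighbourhood of a graph in the $2$--skeleton. The number of bricks and the number of arcs in this graph are bounded independently of $n_0$.
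\end{proposition}

\begin{proof}
We first show that all but boundedly many intersections of $\Gamma$ with the passages lie on a bounded number of disjoint prisms. Cut the passages along edges with $n_e>n_0$ at the triples, obtaining boundedly many spirals. In a spiral, the arcs $p_ip_{i+1}$ and $p_{i+2}p_{i+3}$ cobound a rectangle with two segments of $\Gamma$, and these rectangles line up to form a corridor. Call a rectangle \emph{clean} if it meets no vertex ball, no marked object, no passage with $n_e=n_0$, and no end of a spiral. The clean rectangles fall into a number of consecutive runs that is bounded independently of $n_0$, and boundedly many rectangles are left over.

Any other strand of a passage in a clean rectangle runs from one segment of $\Gamma$ to the other. For otherwise an innermost strand would join two points adjacent on $\Gamma$, which in a spiral happens only at an end. Thus a fixed collection of strands follows each run, and by Lemma~\ref{lem:spiral}(1) they belong to different spirals. After trimming its ends, the run sweeps out the vertical boundary of a prism. Two such annuli are disjoint or overlap in a common subannulus, so further trimming makes them disjoint. We take the top and bottom of each prism to be convex discs with a single dividing arc, meeting the faces in arcs parallel to chords.

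By flexibility, the faces may be ruled by Legendrian arcs transverse to the chords along the sides of the prisms. Together with the lines $\{pt\}\times[0,1]$ in the tubes, these rulings extend to a fibration of each prism by Legendrian intervals. Indeed, a vertical cylinder in $\ker(\cos z\,dx-\sin z\,dy)$ also meets its dividing set in two helices. They have the same handedness as in a prism, because vertical lines in this model cannot be destabilised \cite{Ka}. Now apply (F1).

Cut the faces and tubes wherever a prism ends. The prisms, the thickened strips of faces between them, and the pieces of tubes they surround are our bricks. Everything else is bounded, so there are finitely many combinatorial types. For each type, the numbers of turns in the bricks form a non-negative integer solution of a system of linear equations. Every such solution is the sum of one of a computable finite set of solutions and a non-negative solution of the homogeneous system. The first summand defines $\xi_0$ and the second defines $F$. Let $N$ be the union of the bricks where $F$ has positive weight. The required graph consists of the vertex balls, the parts of edges outside $N$, and the arcs in which the ends of the prisms meet the faces.
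\end{proof}

We say that $(N,\xi_0,F)$ \emph{presents} the state. Any graph of bounded size that is transverse to the intervals and disjoint from $F$ may be removed from $N$. We call this \emph{slitting}. It produces one of finitely many smaller domains, which still carries $F$.

We will need the following picture of $N$. Let $\widetilde F$ be the boundary of a neighbourhood $\nu(F)$, so that $\widetilde F$ is a union of tori. Up to isotopy, $N=\nu(F)\cup J$, where $J$ is an $I$--bundle attached along its horizontal boundary to $\widetilde F$, and the vertical boundary of $J$ is $\partial_vN$. Call the components of $J\cap\widetilde F$ \emph{soles}. Each sole is \emph{trivial} (contained in a disc), \emph{annular} (an essential annulus with holes), or \emph{filling} (a torus with holes). The boundaries of the soles have bounded total length, although the soles themselves may be large.

\begin{lemma}\label{lem:box}
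Let $F$ be a union of tori and Klein bottles fully carried by $N$. After slitting along a graph of bounded size, $N$ becomes a box, and it remains a box if any components of $J$ are deleted. Unless $N$ has a Sol manifold as a connected summand, each component of the graph may be taken to meet $\partial N$.
\end{lemma}

\begin{proof}
A \emph{stack} is a component of the union of $\nu(F)$ with the parts of $J$ that have filling soles. It is a punctured copy of $T^2\times I$, of the twisted $I$--bundle over the Klein bottle, or of a closed torus bundle or semi-bundle. Call it \emph{coherent} if it has a Seifert fibration in which all annular soles on its boundary are vertical.

Suppose that every stack is coherent. The decomposition into stacks and the remaining components of $J$ splits $\pi_1(N)$ as a graph of groups, once each group is replaced by its image in $\pi_1(N)$. Every edge group is trivial or is generated by the fibre of the adjacent stack. In the second case it is normal in both adjacent vertex groups, since it has index at most two in the group of the component of $J$. Hence $\pi_1(N)$ is a free product of cyclic groups, virtually nilpotent groups, and groups with a non-trivial cyclic normal subgroup. By the Seifert fibre space theorem \cite{CJ,Ga} and geometrisation, $N$ is a box. The same argument applies after deleting components of $J$.

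It remains to make the stacks coherent. A curve on a torus of a stack can be pushed along the intervals through the stack, being diverted around the holes. The holes are bounded in number and perimeter, so bounded curves remain bounded.

We claim that each incoherent stack has a torus containing bounded essential curves $a,b$ of different slopes. If the stack has boundary, take $a$ to be a boundary curve of an annular sole. Obtain $b$ by pushing through the stack either a boundary curve of an annular sole at the other end or, in the twisted case, $a$ itself.

If the stack is closed, it is a punctured Sol manifold. Let $a$ be a shortest essential curve on any of its tori, of length $\ell$. If $\ell$ is large, a curve of length at most $2\ell$ that is shortest in its isotopy class visits each hole boundedly often. Pushing $a$ around the stack a few times then gives a curve $b$ of length less than $1.1\ell$ which meets $a$ essentially at least three times, as the monodromy is Anosov. The shortest arc of $a\setminus b$, closed up by at most half of $b$, is an essential curve shorter than $\ell$. This contradiction bounds $\ell$ and proves the claim.

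Push $a\cup b$ into the adjacent part of $J$ and slit along it. All soles on that torus become trivial, and no new slopes are created elsewhere. There are boundedly many incoherent stacks, and so this finishes the proof.
\end{proof}

\subsection{Anchors}

A \emph{rung} on a state is a Legendrian realisation of an arc in a face, with its ends joined radially to the edges. The resulting points on the edges are its \emph{feet}.

\begin{definition}
An \emph{anchor} on a state is a Legendrian graph $\Theta$, made of vertex balls, subarcs of edges and rungs, whose exterior is a box. Its \emph{breadth} is the number of subarcs and rungs. Its \emph{length} is the total number of turns on the subarcs plus the number of intersections of the rungs with chords.
\end{definition}

We identify $\Theta$ with the window $\nu(\Theta)$, whose size is bounded in terms of the breadth and length.

An anchor \emph{blocks} a triple if the zone of the triple contains a foot or an end of one of the subarcs. The number of blocked triples is at most a constant times the breadth. If $x$ is not blocked, then $\Theta$ passes to an anchor on a state for $\Lambda_x$. Either $\Theta$ is unchanged, or one of its subarcs is destabilised. The new anchor has the same breadth and no greater length, and its window contains the old one. Thus we may carry an anchor through any number of unblocked destabilisations without leaving its class of linked windows.

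\begin{proposition}\label{prop:anchor}
Consider a state with at most $C$ triples.
\begin{enumerate}
\item It has an anchor whose length is bounded and whose breadth is bounded independently of $n_0$. The anchor may be chosen to avoid a given bypass attaching arc on a face.
\item Any two of its anchors are $H$--linked, where $H$ is bounded in terms of $C$ and their breadths and lengths.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), mark the chords meeting the attaching arc, present the state, and slit $N$ as in Lemma~\ref{lem:box}. The slits may be taken in the $2$--skeleton. Add them to the graph in Proposition~\ref{prop:chart}. The exterior of the result is the slit domain with $0$-- and $1$--handles attached, so it is a box. The length is bounded since $\xi_F=\xi_0$ near the graph.

For (2), mark every chord and every turn of an edge that meets either anchor, then present the state and slit. The complement of the resulting box is one of finitely many windows, and it contains each anchor in one of finitely many positions.
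\end{proof}

\section{Resetting an anchor}\label{sec:reset}

The breadth of the anchor in Proposition~\ref{prop:anchor} depends on the number of triples, and the number of triples that it can block depends on its breadth. This section breaks the circle.

\begin{proposition}[Reset]\label{prop:reset}
There is a constant $c_0$, depending only on $\tau$, for which the following holds. Given $C$, one can compute $E$ and $L$ such that if $\Lambda$ has a state with at most $C$ triples, then $\Lambda$ is joined by a path of height at most $h(\Lambda)+E$ to a skeleton with an anchor of breadth at most $c_0$ and length at most $L$. This anchor is linked to those on the original state.
\end{proposition}

We first simplify the fibred domain until it is bounded by spheres and tori, and then make its boundary normal.

\subsection{Untwisting}

A \emph{disc of contact} is a carried disc $P$ whose boundary lies in the interior of $\partial_vN$. Write $|P|=|P\cap G|$. Colin--Giroux--Honda eliminate such discs by changing the contact structure through Dehn twists \cite{CGH,CGH2}. We need a version in which the height stays under control.

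\begin{lemma}\label{lem:transfer}
Suppose that two discs of contact on the same component of $\partial_vN$ have different values of $|\cdot|$. Then there is a disjoint such pair $P,P'$ with $|P|>|P'|$, and there are computable $m$ and $E$ with the following property. If $(N,\xi_0,F)$ presents a state for $\Lambda$ and all weights of $F$ are at least $m$, then $(N,\xi_0,F-P+P')$ presents a state for a skeleton $\Lambda'$ that is joined to $\Lambda$ by a path of height at most $h(\Lambda)+E$. The path and the change of presentation are supported in $N$.
\end{lemma}

\begin{proof}
Make the two given discs transverse, with disjoint boundaries. A circle of intersection that is innermost on the second disc bounds a subdisc in each. The subdiscs leave the circle in the same horizontal direction, as otherwise they would form a carried sphere. Exchanging them gives a disc of contact that is disjoint from the first disc and meets the second in fewer circles. Repeating this joins the two discs by a sequence in which consecutive terms are disjoint, and some consecutive pair will serve as $P,P'$.

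Push the annulus of $\partial_vN$ between $\partial P$ and $\partial P'$ slightly into $N$, and call it $A$. Then $S=P\cup A\cup P'$ is an embedded sphere. Orient the intervals along $S$ so that $P$ is above $P'$ at $A$; the other case is symmetric. Let $\sigma$ be the map which moves up an interval until the contact plane has made one full turn. Where it is defined, $\sigma$ is a contactomorphism preserving $G$.

If $m$ is large, we may position the discs so that the layer between $P$ and $\sigma P$ and the layer between $\sigma^{-1}P'$ and $P'$ are disjointly embedded in $N$, with a fixed position near $A$. To see this, note that the conditions on the heights of the sheets are convex and can be met locally, and use a partition of unity.

Perturb $S$ to be convex, with $\partial P$ and $\partial P'$ Legendrian and with $S\cap G$ on the dividing set. Let $S_1$ be the convex sphere obtained by replacing $P$ with $\sigma P$ and lengthening $A$, and put $S_2=\sigma^{-1}S_1$. Thus $S_2$ is obtained from $S$ by replacing $P'$ with $\sigma^{-1}P'$. Let $R_i\cong S^2\times I$ be the region between $S$ and $S_i$, thickened by an invariant collar of $S$.

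The boundaries of $R_1$ and $R_2$ are identified by the identity on one side and by $\sigma^{-1}$ on the other. Cutting out $R_1$ and gluing in $R_2$ changes $\xi_F$ to $\xi_{F-P+P'}$. Both regions are tight, so by (F1), this leaves the contact structure unchanged up to an isotopy supported in $R_1$. Equivalently, it replaces the Legendrian tangle $G\cap R_1$ by a smoothly isotopic one, and this defines $\Lambda'$.

It remains to bound the number of stabilisations relating the tangles. The twisting along $\partial P$ and $\partial P'$ is bounded, so each disc has boundedly many dividing arcs. A diffeomorphism of $P\cup P'$ which fixes the boundary and preserves $S\cap G$ therefore takes the dividing set to one of a finite list. Apply this diffeomorphism to every sphere in $S^2\times I$. Since the dividing sets at the two ends correspond under $\sigma$, both ends are simplified at once. The tangles remain product tangles with bounded twisting, and their exteriors are tight handlebodies with bounded boundary dividing sets. So the pair of tangles lies in a computable finite list, and (F3) bounds $E$.
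\end{proof}

\begin{lemma}\label{lem:untwist}
Given $(N,\xi_0)$, one can compute $E$ and a finite list of pairs $(N',\xi_0')$ in which $N'$ is a box bounded by spheres and tori, such that the following holds. Any skeleton $\Lambda$ with a state presented by $(N,\xi_0,F)$ is joined by a path of height at most $h(\Lambda)+E$ to one presented by a pair on the list. The window $M\setminus N'$ is linked to the anchors on the original state.
\end{lemma}

\begin{proof}
Slit $N$ as in Lemma~\ref{lem:box}. Then $M\setminus N$ is a window containing an anchor of bounded size. Everything that follows takes place inside this box, so the resulting windows are nested and no Sol summand can reappear. Later slits thus meet the boundary of the domain. The number of sheets above such a slit is determined by the old weights, so slitting does not increase the dimension of the cone of weights. We induct on this dimension.

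Suppose first that Lemma~\ref{lem:transfer} applies. Each application lowers the height, so we may repeat it until some weight is less than $m$. Write the resulting surface as a sum of fundamental solutions of the weight equations, and let $F_0$ be the sum of those that use this brick. Then $F_0$ is bounded. Replace $\xi_0$ by $\xi_{F_0}$, and discard the bricks not used by the remaining summands. The cone now has smaller dimension, so we slit again and apply the inductive hypothesis.

Otherwise, all discs of contact on a given annulus have the same value of $|\cdot|$, and so their sizes are bounded independently of $F$. The outermost boundary curve of a trivial sole bounds a disc in $\widetilde F$ containing the sole, and this disc can be pushed to a disc of contact. Hence the components of $J$ with a trivial sole have bounded size. Delete them. The result $N'$ is one of finitely many domains, it carries $F$, and it is a box by Lemma~\ref{lem:box}. No remaining sole lies in a disc, so $\partial_hN'$ consists of discs, annuli and tori. Thus $\partial N'$ consists of spheres and tori.

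To make this dichotomy computable, run two searches. One looks for a pair of discs as in Lemma~\ref{lem:transfer}. The other looks for finitely many ways of cutting $N$ along carried surfaces with boundary in $\partial_vN$, such that the resulting domains are bounded by spheres and tori and together carry every surface fully carried by $N$. The last condition concerns finitely many rational cones and can be checked. We have shown that one of the searches succeeds.
\end{proof}

\subsection{Normalising}

\begin{lemma}\label{lem:normal}
Suppose that $(N,\xi_0,F)$ presents a state for $\Lambda$, where $N$ is a box bounded by spheres and tori. Then $\Lambda$ is joined by a path of height at most $h(\Lambda)+E$ to a skeleton with an anchor $\Theta$ that is linked to $M\setminus N$. The rungs of $\Theta$ are the normal arcs of a closed normal surface $S$, and its subarcs end on $S$ or at vertex balls. Both $E$ and the size of $\Theta$ are bounded in terms of $(N,\xi_0)$.
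\end{lemma}

\begin{proof}
Let $W$ be a slight enlargement of $N$, and normalise $\partial W$ by Kneser's procedure \cite{Ma}. Throughout, $W$ will be a box bounded by spheres and tori, and $N$ will be contained in the union of $W$ and some $0$-- and $1$--handles disjoint from the edges. There are three kinds of step.

We may compress $\partial W$ along a disc disjoint from the edges. If the disc is outside $W$, add its neighbourhood to $W$. If it is inside, remove its neighbourhood from $W$ and retain it as a $1$--handle.

We may discard an innermost sphere lying inside a tetrahedron. The ball it bounds is either added to $W$ or retained as a $0$--handle.

Finally, we may remove a bigon between $\partial W$ and an edge. If the bigon is outside $W$, enlarge $W$ across it. If it is inside, isotope the triangulation instead, replacing the subarc of the edge by a parallel arc just outside $W$ and disjoint from the handles.

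Only the last operation moves the edges. The new arc and its endpoints lie outside $N$, where the contact structure is $\xi_0$. Choose a Legendrian approximation of it once and for all, stabilised enough to respect the floor. Each new skeleton then meets $N$ in some of the original intervals and is fixed outside $N$, so its height exceeds $h(\Lambda)$ by a bounded amount at most. Consecutive skeleta differ by unknotted arcs in a neighbourhood of the bigon, and Lemma~\ref{lem:arcs} joins them by a path of controlled height.

At the end $S=\partial W$ is normal. Let $\Theta$ consist of the normal arcs of $S$ and the part of the $1$--skeleton outside $W$, including the vertex balls. Its exterior is $W$ with $0$-- and $1$--handles attached, so it is a box. By general position $\Theta$ misses the retained handles, and hence it lies in $M\setminus N$. Fix a Legendrian approximation there. After boundedly many stabilisations, each of its arcs has negative twisting relative to the adjacent faces. The faces can then be made convex so that $\Theta$ is an anchor.
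\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reset}]
Apply Proposition~\ref{prop:chart} and Lemmas~\ref{lem:untwist} and~\ref{lem:normal}. Then destabilise along unblocked triples, carrying $\Theta$, until every triple is blocked. The final state has boundedly many triples. All bounds so far depend only on $C$.

We claim that a sufficiently long prism in this state meets each passage at most once. Suppose that the core curve $\gamma$ of its vertical boundary meets a passage twice. By Lemma~\ref{lem:spiral}(1), the part of the passage between these points is not a spiral, so it contains a triple. This triple is blocked, so the same part of the edge contains a point of $S$. Let $\delta$ be the normal triangle or quadrilateral curve of $S$ through that point, on the boundary of the same chamber. The curve $\delta$ meets the edge exactly once, so it separates the two points of $\gamma$, and hence it crosses $\gamma$. But $\delta$ follows $\Theta$ and meets the dividing set boundedly often, so it cannot reach the middle of a long prism. This proves the claim.

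Present the state as in Proposition~\ref{prop:chart}, treating short prisms as part of the bounded data. By the claim, the resulting surface $F$ is a normal surface for $\tau$. Form a new fibred domain carrying $F$ by enclosing all parallel normal discs in each tetrahedron in a single cylinder. The number of its bricks depends only on $\tau$. Apply Lemma~\ref{lem:box} to this domain. As in Proposition~\ref{prop:anchor}, we obtain a graph $\Theta'$ in the $2$--skeleton whose exterior is a box and whose breadth is at most a constant $c_0$ depending only on $\tau$.

The graph $\Theta'$ is disjoint from $F$, and $\xi_F=\xi_0$ away from $F$. So $\Theta'$ is an anchor whose length is bounded in terms of $C$. It is linked to $\Theta$ by Proposition~\ref{prop:anchor}(2).
\end{proof}

\section{Proof of the effective Giroux Correspondence}\label{sec:proof}

\begin{theorem}\label{thm:anchors}
Given $\tau$ and $c_1$, one can compute a floor $n_0$ with the following property. For each $L_1$ one can compute $H$ such that, in any tight contact structure on $M$, any two anchors of breadth at most $c_1$ and length at most $L_1$ are $H$--linked. The anchors may lie on arbitrary states.
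\end{theorem}

\begin{proof}
The order in which the constants are chosen matters. Let $C_1$ be as in Proposition~\ref{prop:flexible}. Choose $c$ to exceed $c_0$, $c_1$ and the breadth given by Proposition~\ref{prop:anchor}(1) for $C_1$. Choose $n_0$ large compared with $c$. Let $C_2\ge C_1$ exceed the number of triples that an anchor of breadth $c$ can block. Let $E$ be given by Proposition~\ref{prop:reset} for $C_2$. Choose $L$ to exceed $L_1$, the length in that proposition, and the length given by Proposition~\ref{prop:anchor}(1) for $C_1$. Call an anchor \emph{small} if it has breadth at most $c$ and length at most $L$. Finally, take $H$ large enough for the comparisons below, all of which involve bounded anchors on states with boundedly many triples.

By induction on height, we assign to each skeleton a class $\mathcal I(\Lambda)$ of $H$--linked windows such that:
\begin{enumerate}
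\item[(a)] $\mathcal I$ is unchanged by destabilisation;
\item[(b)] every small anchor on a state for $\Lambda$ belongs to $\mathcal I(\Lambda)$.
\end{enumerate}
Since any two skeleta are joined by a path, this will prove the theorem. Assume that (a) and (b) hold below height $h$, and consider a state for a skeleton $\Lambda$ of height $h$.

\medskip
\noindent\emph{Step 1: If there are more than $C_1$ triples, then $\mathcal I(\Lambda_x)$ is the same for all triples $x$.} This follows from Proposition~\ref{prop:flexible}(1) and (2) and the inductive hypothesis.

\medskip
\noindent\emph{Step 2: If $\Theta$ is a small anchor and $x$ is a triple, then $\Theta\in\mathcal I(\Lambda_x)$.} If there are more than $C_2$ triples, then by Step 1 we may assume that $x$ is not blocked. Otherwise, slide the feet of $\Theta$ and the ends of its subarcs out of the zone of $x$, keeping their order along the edge. There is room to do so by the choice of $n_0$. Sliding preserves the breadth and increases the length by a bounded amount, and the new anchor is linked to the old by Proposition~\ref{prop:anchor}(2). In either case we can carry the anchor to $\Lambda_x$.

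Continue to destabilise along unblocked triples for as long as possible. When all triples are blocked there are at most $C_2$ of them, so we may slide the anchor to free one and go on. Stop at the first state which either has no triples, or has at most $C_2$ triples and height at most $h-E-1$. We slide at most $E+1$ times, so the length of the anchor remains bounded. The final skeleton $\Lambda'$ satisfies $\mathcal I(\Lambda')=\mathcal I(\Lambda_x)$ by (a).

If the final state has no triples, it has a small anchor by Proposition~\ref{prop:anchor}(1). If it has height at most $h-E-1$, then Proposition~\ref{prop:reset} joins $\Lambda'$, by a path of height less than $h$, to a skeleton with a small anchor. In both cases the small anchor is linked to the one we carried, and by the inductive hypothesis it belongs to $\mathcal I(\Lambda')$. Thus $\Theta\in\mathcal I(\Lambda_x)$.

\medskip
\noindent\emph{Step 3: The class of a state.} If the state has more than $C_1$ triples, give it the class found in Step 1. If not, it has small anchors, and they are all linked by Proposition~\ref{prop:anchor}; give it their class. By Step 2, in both cases the class of the state contains all its small anchors and equals $\mathcal I(\Lambda_x)$ for all its triples $x$.

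\medskip
\noindent\emph{Step 4: The class does not depend on the faces.} Move one face across a bypass. If the original state has more than $C_1$ triples, then Proposition~\ref{prop:flexible}(3) gives a destabilisation common to both states. Otherwise, Proposition~\ref{prop:anchor}(1) gives a small anchor avoiding the attaching arc, and this lies on both states. By Step 3, the two classes agree.

\medskip
Define $\mathcal I(\Lambda)$ to be this common class, so that (b) holds. Any destabilisation of $\Lambda$ is given by a bypass along a passage, and the faces may be chosen disjoint from that bypass. So it has the form $\Lambda_x$ for some state, and (a) holds too.
\end{proof}

\begin{theorem}\label{thm:effective}
The class of all closed $3$--manifolds is effective.
\end{theorem}

\begin{proof}
By \cite{Co,DG} and Corollary~\ref{cor:box}, we may assume that $M$ is irreducible and not Seifert fibred. Fix a triangulation $\tau$. Destabilising any skeleton as far as possible leads to a state with no triples, which has an anchor $\Theta_0$ of bounded size. By Lemma~\ref{lem:glue}, every mild structure has a model of bounded size.

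Now take two models of size at most $n$ for the same mild contact manifold. After searching for a smooth identification of each with $M$, we may regard them as windows in $(M,\xi)$ containing skeleta of bounded height for the triangulations $\tau$ and $\varphi(\tau)$. Here $\varphi$ is an unknown diffeomorphism of $M$. An entire skeleton is an anchor, so if $\varphi$ is isotopic to the identity, then Theorem~\ref{thm:anchors} shows that the models are linked.

To remove this assumption, we use a computable generating set for the mapping class group of $M$, obtained in the standard way from the geometric decomposition \cite{Jo,Ku,Ma}. A subgroup of finite index is generated by twists along the decomposing tori and by fibre-preserving maps of the Seifert pieces. The cosets are distinguished by a permutation of the pieces, isometries of the hyperbolic pieces, and finitely many possible maps of the tori, and the homeomorphism algorithm determines which of these occur. If $M$ is a Sol manifold, the group is finite and explicit.

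For each generator $g$, choose a common subdivision $\tau_g$ of $\tau$ and an isotopic copy of $g(\tau)$. The graph $\Theta_0$, in general position, consists of boundedly many subarcs and rungs for $\tau_g$. Take a Legendrian approximation of its union with the $1$--skeleton of $\tau_g$, using a fixed and sufficiently stabilised approximation of $\Theta_0$ inside $\nu(\Theta_0)$. This gives a $\tau_g$--anchor of bounded size that is linked to $\Theta_0$. The same construction applies to $g(\tau)$. By Theorem~\ref{thm:anchors} for $\tau_g$, the bounded anchors for $\tau$ and for $g(\tau)$ are linked.

The bound is independent of the contact structure, so it applies equally to $\psi(\tau)$ and $\psi g(\tau)$ for every $\psi$. Writing $\varphi$ as a word in the generators shows that the two models are linked, with a bound that does not depend on the length of the word. Lemma~\ref{lem:glue} completes the proof.
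\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:alg} and~\ref{thm:GC} and Corollary~\ref{cor:stein}]
An open book or a Legendrian surgery diagram can be converted algorithmically into a model. Suppose that one of two given models is mild. If they are contactomorphic, then both are mild, and Theorem~\ref{thm:effective} gives a computable bound on the size of a certificate. Checking all certificates up to this size proves Theorem~\ref{thm:alg}.

There are finitely many open books of size at most $n$. For each pair with a certificate within the bound, search for a common positive stabilisation. The search terminates by the Giroux Correspondence. Let $f_t(n)$ be the largest number of stabilisations used. This proves Theorem~\ref{thm:GC}.

The Stein fillable contact manifolds are exactly the Legendrian surgeries on links in the standard $\#^kS^1\times S^2$ \cite{Go}, and they have no Giroux torsion \cite{Gay}. So the case $t=0$ compares any two of them. To list them without repetition, enumerate the diagrams and discard each one that is equivalent to an earlier one.
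\end{proof}

\section{Unbounded torsion}

Sections~\ref{sec:decomp} and~\ref{sec:reset} and Theorem~\ref{thm:anchors} use only tightness. They show that an arbitrary isotopy between tight contact structures can be replaced by a sequence of bounded changes outside boxes. The torsion bound enters through Proposition~\ref{prop:base}, where it limits the contents of thickened tori, vertical circle bundles and flat manifolds.

Without such a bound, the sequence of linked windows still exists, but the torsion layers in their complements can be arbitrarily thick, and the proof of Lemma~\ref{lem:glue} no longer involves a finite set of models. We do not know how to compute a torsion bound from an open book. Similarly, we have allowed arbitrary diffeomorphisms when simplifying multicurves in the base of a circle bundle, and this is why our algorithm decides contactomorphism rather than isotopy.

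\begin{thebibliography}{CGH2}

\bibitem[BHH]{BHH} J.~Breen, K.~Honda and Y.~Huang, \emph{The Giroux correspondence in arbitrary dimensions}, arXiv:2307.02317.

\bibitem[CJ]{CJ} A.~Casson and D.~Jungreis, \emph{Convergence groups and Seifert fibered $3$--manifolds}, Invent. Math. 118 (1994).

\bibitem[Co]{Co} V.~Colin, \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris 324 (1997).

\bibitem[CGH]{CGH} V.~Colin, E.~Giroux and K.~Honda, \emph{Finitude homotopique et isotopique des structures de contact tendues}, Publ. Math. IH\'ES 109 (2009).

\bibitem[CGH2]{CGH2} V.~Colin, E.~Giroux and K.~Honda, \emph{Notes on the isotopy finiteness}, arXiv:math/0305210.

\bibitem[DG]{DG} F.~Ding and H.~Geiges, \emph{A unique decomposition theorem for tight contact $3$--manifolds}, Enseign. Math. 53 (2007).

\bibitem[DP]{DP} I.~Dynnikov and M.~Prasolov, \emph{An algorithm for comparing Legendrian knots}, arXiv:2309.05087.

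\bibitem[El]{El} Y.~Eliashberg, \emph{Contact $3$--manifolds twenty years since J.~Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem[EF]{EF} Y.~Eliashberg and M.~Fraser, \emph{Topologically trivial Legendrian knots}, J. Symplectic Geom. 7 (2009).

\bibitem[FT]{FT} D.~Fuchs and S.~Tabachnikov, \emph{Invariants of Legendrian and transverse knots in the standard contact space}, Topology 36 (1997).

\bibitem[Ga]{Ga} D.~Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992).

\bibitem[Gay]{Gay} D.~Gay, \emph{Four-dimensional symplectic cobordisms containing three-handles}, Geom. Topol. 10 (2006).

\bibitem[GHV]{GHV} P.~Ghiggini, K.~Honda and J.~Van Horn-Morris, \emph{The vanishing of the contact invariant in the presence of torsion}, arXiv:0706.1602.

\bibitem[Gi91]{Gi91} E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem[Gi00]{Gi00} E.~Giroux, \emph{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. 141 (2000).

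\bibitem[Gi01]{Gi01} E.~Giroux, \emph{Structures de contact sur les vari\'et\'es fibr\'ees en cercles au-dessus d'une surface}, Comment. Math. Helv. 76 (2001).

\bibitem[Gi02]{Gi02} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing 2002, Vol. II.

\bibitem[Go]{Go} R.~Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).

\bibitem[Ho1]{Ho1} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

\bibitem[Ho2]{Ho2} K.~Honda, \emph{On the classification of tight contact structures II}, J. Differential Geom. 55 (2000).

\bibitem[Ho3]{Ho3} K.~Honda, \emph{Factoring nonrotative $T^2\times I$ layers}, Geom. Topol. 5 (2001).

\bibitem[Ho4]{Ho4} K.~Honda, \emph{Gluing tight contact structures}, Duke Math. J. 115 (2002).

\bibitem[Jo]{Jo} K.~Johannson, \emph{Homotopy equivalences of $3$--manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

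\bibitem[Ka]{Ka} Y.~Kanda, \emph{The classification of tight contact structures on the $3$--torus}, Comm. Anal. Geom. 5 (1997).

\bibitem[Ku]{Ku} G.~Kuperberg, \emph{Algorithmic homeomorphism of $3$--manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019).

\bibitem[LSV]{LSV} J.~Licata, M.~Scharitzer and V.~V\'ertesi, \emph{The Giroux Correspondence in dimension $3$}, arXiv:2408.01079.

\bibitem[LV]{LV} J.~Licata and V.~V\'ertesi, \emph{Heegaard splittings and the tight Giroux Correspondence}, arXiv:2309.11828.

\bibitem[Ma]{Ma} S.~Matveev, \emph{Algorithmic topology and classification of $3$--manifolds}, 2nd ed., Springer, 2007.

\end{thebibliography}

\end{document}
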